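\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\iprod}[2]{\langle #1,#2\rangle}
\newcommand{\argmax}{\mathop{\rm argmax}}
\newcommand{\sign}{\mathop{\rm sign}}

\title{Computational Guarantees of Lloyd-Type Algorithms on Networks:\\
Local Max-Cut in Smoothed Polynomial Time on Every Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a weighted network, the label update of Lloyd's algorithm moves a node to the community to which it is most strongly connected. The same update is known as label propagation and, with the signs of the weights reversed, as the FLIP algorithm for max-cut. It stops quickly in practice but takes exponential time in the worst case. Whether a small random perturbation of the edge weights makes the running time polynomial is a well-known question in smoothed analysis. Polynomial bounds were known for complete graphs and for very sparse graphs. For a general graph on $n$ nodes, the best bound was $n^{O(\sqrt{\log n})}$.

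We prove a polynomial bound for every graph, every fixed number of communities and every initializer. The nodes may be visited in any order that is independent of the perturbation. This includes cyclic sweeps, random updates and the least-index rule, and a corresponding bound holds for simultaneous updates. In particular, a locally maximum cut of an arbitrary graph can be found in smoothed polynomial time. When the moves are instead chosen by an adversary who sees the weights, we prove the bound $n^{O(\log\log n)}$.
\end{abstract}

\section{Introduction}

Lloyd's algorithm \cite{lloyd} rests on one instruction: give each point the label that fits it best, and repeat. The instruction makes sense for networks as well as for vectors. Each node adopts the label that carries the most weight among its neighbors, possibly after a correction for the sizes of the communities. This rule appears as label propagation \cite{rak}, as the refinement step of community detection \cite{gmzz}, as the dynamics of a Hopfield network \cite{hopfield}, and as local search for the maximum cut \cite{sy}.

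Lu and Zhou \cite{lz} set out to explain why such iterations work so well. For sub-Gaussian mixtures, and for a variant designed for stochastic block models, they showed that $O(\log n)$ iterations give an exponentially small clustering error. Their guarantees require a planted model, a strong signal and an informative initializer. The algorithms are routinely run when none of these is available, and they still stop quickly. Worst-case analysis does not account for this. Lloyd's algorithm can take exponentially many iterations in the plane \cite{vattani}. On weighted networks, finding a stable labeling is PLS-complete, and there are instances on which every order of the updates takes exponential time \cite{sy}.

Smoothed analysis \cite{st} asks whether the bad instances survive a little noise. It gives a computational guarantee without any model of the clusters. For Euclidean data, Arthur, Manthey and R\"oglin \cite{amr} proved that Lloyd's algorithm has polynomial smoothed complexity. For networks, the question is that of the smoothed complexity of local max-cut. It has been studied in a series of papers \cite{et,er,abpw,bcc,cgvyz}, and to our knowledge the following has remained open. On an arbitrary graph with perturbed edge weights, do the usual label updates stop after polynomially many steps? Does any algorithm find a stable labeling in polynomial time?

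\subsection{Our contributions}

We answer both questions affirmatively. The simplest case is that of two labels. Given a cut of a weighted graph, FLIP moves one node to the other side whenever this increases the weight of the cut.

\begin{thm}\label{thm:intro}
Let $G$ be any graph on $n$ nodes, with independent edge weights in $[-1,1]$ whose densities are bounded by $\phi$. Suppose that FLIP sweeps through the nodes cyclically, or moves a uniformly random improving node, or moves the improving node of least index. Then, from any initial cut, which may depend on the weights, the expected number of moves is at most $\phi n^{C}$ for a universal constant $C$.
\end{thm}

Only the edges of $G$ are perturbed, and there is no condition on the degrees. The paper has three main contributions.

First, we prove the bound $\phi n^{O(k^4)}$ for $k$ labels and for every schedule of updates that is independent of the weights (Theorem \ref{thm:main}). The result allows a penalty on community sizes. It also covers simultaneous updates, as in Lloyd's original iteration, and best-response dynamics in network coordination games.

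Second, we consider completely arbitrary improving moves. We show that the longest improving sequence has expected length at most $\phi n^{O(k\log\log n)}$ (Theorem \ref{thm:any}). The previous exponents were of order $\sqrt{\log n}$ for two labels \cite{cgvyz} and $\log n$ for a fixed larger number of labels \cite{bcc}. We do not obtain a polynomial bound in this adversarial setting.

Third, we introduce two ways to avoid the union bound over sequences of moves on which earlier proofs rely. For scheduled updates, we show that a slow run can be reconstructed from a few hints and the exact values of a few linear functions of the weights. We take a union bound over the hints only, and handle the real values by a volume argument. For arbitrary moves, we count the slow sequences for the realized weights, recursively over time intervals, so that the same randomness can be used in many disjoint intervals.

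\subsection{Related work on the smoothed complexity of label updates}

Els\"asser and Tscheuschner \cite{et} proved a polynomial bound for FLIP on graphs of logarithmic maximum degree. Schwartzman \cite{schwartzman} proved one for graphs of arboricity $O(\log^{1-c}n)$. Angel, Bubeck, Peres and Wei \cite{abpw} settled the complete graph, where every pair of nodes receives noise. Bibak, Carlson and Chandrasekaran \cite{bcc} improved their exponent and treated three labels on the complete graph.

For general graphs, Etscheid and R\"oglin \cite{er} proved the bound $\phi n^{O(\log n)}$. Chen, Guo, Vlatakis-Gkaragkounis, Yannakakis and Zhang \cite{cgvyz} improved it to $\phi n^{O(\sqrt{\log n})}$. Quasi-polynomial bounds are known for any fixed number of labels \cite{bcc} and for network coordination games \cite{bkm}. All these results hold for arbitrary improving moves, so they should be compared with both of our theorems. In the other direction, Michel and Scott \cite{ms} showed that the smoothed complexity can be superpolynomial if three nodes may move at once.

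Several of our ingredients come from earlier work. Adding up the gains of one node to cancel the unknown initial labels, and then using the rank of the resulting linear functions, is the method of \cite{er}, extended to more labels in \cite{bcc,bkm}. The passage to a time window with many repeated nodes appears in \cite{er,abpw}. The counting step in Lemma \ref{lm:sign} is a variant of a lemma of Goemans on geometrically decreasing subset sums; see \cite{radzik}. Bounding a running time through a short record of the run is in the spirit of \cite{mt}.

\subsection{Organization and Notation}

Section \ref{sec:model} describes the model and the algorithm. Section \ref{sec:main} states the main results, and Section \ref{sec:app} gives three applications. Section \ref{sec:diss} discusses what remains open. The polynomial bound is proved in Section \ref{sec:proof}. The appendices contain the proof for arbitrary moves and the proofs of the technical lemmas.

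We write $[m]=\{1,\dots,m\}$ and use $\I\{\cdot\}$ for indicators. The function $\sign$ takes values in $\{-1,0,1\}$. The letter $C$ denotes a universal constant whose value may change. We assume $n\ge3$ and $2\le k\le n$.

\section{Model and algorithm}\label{sec:model}

\subsection{Perturbed networks}

Let $w=(w_1,\dots,w_p)$ be independent random weights in $[-1,1]$, each with a density bounded by $\phi\ge1/2$. For instance, $w_e$ may be uniform on an interval of length $1/\phi$ chosen by an adversary. Let $\lambda$ be a nonrandom penalty such that
\begin{equation}\label{eq:lambda}
\lambda=0\qquad\text{or}\qquad \frac1{\phi n^2}\le|\lambda|\le1 .
\end{equation}

In the \emph{network model}, the weights are indexed by the edges of an arbitrary graph on $[n]$. We set $A_{ij}=w_e$ if $e=\{i,j\}$ is an edge, and $A_{ij}=0$ otherwise. For a labeling $z\in[k]^n$, the objective and the score of label $h$ at node $i$ are
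\begin{equation}\label{eq:network}
F(z)=\sum_{i<j}(A_{ij}-\lambda)\,\I\{z_i=z_j\},\qquad
B_{ih}(z)=\sum_{j\ne i}(A_{ij}-\lambda)\,\I\{z_j=h\}.
\end{equation}

The proofs are no harder in the following \emph{pairwise model}:
\begin{equation}\label{eq:pairwise}
F(z)=\sum_{i<j}J_{ij}(z_i,z_j),\qquad B_{ih}(z)=\sum_{j\ne i}J_{ij}(h,z_j).
\end{equation}
Here $J_{ij}(g,h)=J_{ji}(h,g)$, and each of these entries is specified in advance to be $0$, $-\lambda$, $w_e$ or $w_e-\lambda$ for some $e\in[p]$. A weight \emph{touches} node $i$ if it occurs in some $J_{ij}$. In the network model every weight touches two nodes. In both models $|F|\le n^2$.

\subsection{The label update}

A move of \emph{type} $(i,g,h)$ changes the label of node $i$ from $g$ to $h\neq g$. Its \emph{gain} is the change in $F$, namely $B_{ih}(z)-B_{ig}(z)$. The move is \emph{improving} if the gain is positive. A node is \emph{unstable} if it has an improving move, and a labeling is \emph{stable} if no node is unstable.

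A \emph{schedule} is a sequence $\pi_1,\pi_2,\dots$ of ordered lists of nodes. The steps are divided into consecutive \emph{rounds} of $n$ steps, and in each round every node must occur in at least one list. The algorithm is as follows.
\begin{itemize}
\item[1.] Start from any labeling.
\item[2.] For $t=1,2,\dots$, until the labeling is stable:
\begin{itemize}
\item[2a.] Find the first unstable node $i$ in $\pi_t$. If there is none, go to the next step.
\item[2b.] Replace $z_i$ by the smallest element of $\argmax_{h\in[k]}B_{ih}(z)$.
\end{itemize}
\end{itemize}
Lists of length one give sweeps, in a fixed or a reshuffled order. Taking $\pi_t=(1,\dots,n)$ gives the least-index rule. Independent uniform permutations give the rule that moves a random unstable node. If a whole round passes without a move, the labeling is stable.

For two clusters with symmetric centers and labels $\pm1$, Lloyd's iteration on vectors $y_1,\dots,y_n$ is $z_i\leftarrow\sign\sum_j\iprod{y_i}{y_j}z_j$; see \cite{lz}. Dropping the term $j=i$ and replacing the inner products by the similarities $A_{ij}$ gives the update for (\ref{eq:network}) with $k=2$ and $\lambda=0$. With $\lambda>0$ it is the penalized neighbor vote of \cite{gmzz}.

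\section{Convergence from an arbitrary initializer}\label{sec:main}

\subsection{Scheduled updates}

Let $N$ be the number of rounds needed to reach a stable labeling, maximized over all $k^n$ initializers.

\begin{thm}\label{thm:main}
Consider the pairwise model, and assume that each weight touches at most four nodes. For every schedule, deterministic or random, that is independent of $w$, and every $\delta\in(0,1)$,
\[
\Prob\left\{N>\frac{\phi\, n^{Ck^4}}{\delta}\right\}\le\delta,
\qquad\text{and}\qquad
\E N\le\phi\, n^{Ck^4}.
\]
\end{thm}

The proof is given in Section \ref{sec:proof}. Since the maximum is inside the probability, the initializer may depend on the data in any way. The schedule may depend on the graph and on the distributions of the weights.

\subsection{Arbitrary updates}

Let $N^*$ be the length of the longest sequence of improving moves, from any initializer. Here both the node and its new label may be chosen with full knowledge of $w$.

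\begin{thm}\label{thm:any}
Consider the pairwise model, and assume that each weight touches at most two nodes. For every $\delta\in(0,1)$,
\[
\Prob\left\{N^*>\frac{\phi\, n^{Ck\log\log n}}{\delta}\right\}\le\delta,
\qquad\text{and}\qquad
\E N^*\le\phi\, n^{Ck\log\log n}.
\]
\end{thm}

The proof is given in Appendix \ref{sec:any}. The theorem applies in particular to the rule that always makes the move of largest gain, which is not a scheduled rule.

\section{Applications}\label{sec:app}

\subsection{Community detection with simultaneous updates}

Lloyd's algorithm updates all labels at once. In the network model, the corresponding iteration is
\begin{equation}\label{eq:batch}
z_i^{(s+1)}\in\argmax_{h\in[k]}B_{ih}(z^{(s)}),\qquad i\in[n].
\end{equation}
We break ties in favor of $z_i^{(s-1)}$ if it is a maximizer, and otherwise in favor of the smallest label, with $z^{(-1)}=z^{(0)}$. Iterations of this kind end in a fixed point or a cycle of length two \cite{go,ps}.

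\begin{corollary}
With probability at least $1-\delta$, for every initializer, the iteration (\ref{eq:batch}) satisfies $z^{(s+2)}=z^{(s)}$ for all $s\ge\phi\,n^{Ck^4}/\delta$.
\end{corollary}

\begin{proof}
We use the classical bipartite doubling \cite{bg}. Make an odd and an even copy of every node. For $i\ne j$, let the odd copy of $i$ and the even copy of $j$ have interaction $(A_{ij}-\lambda)\I\{g=h\}$, and set all other interactions to zero. This is a pairwise model on $2n$ nodes in which each weight touches four nodes, and (\ref{eq:lambda}) still holds.

Start both copies at $z^{(0)}$. In each round, visit all odd copies and then all even copies, one at a time. Copies of the same parity do not interact, so after $m$ rounds the two sides carry $z^{(2m-1)}$ and $z^{(2m)}$. Now apply Theorem \ref{thm:main}.
\end{proof}

\subsection{Local max-cut}

Take $\lambda=0$ and replace $w$ by $-w$ in (\ref{eq:network}). Then $F(z)$ equals the weight of the edges between different parts, minus the total weight. Stable labelings are therefore the locally maximum $k$-cuts. A round contains at most $n$ moves, so Theorem \ref{thm:main} gives Theorem \ref{thm:intro} and the following.

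\begin{corollary}
For every fixed $k$ and every graph, the algorithm of Section \ref{sec:model} with cyclic sweeps finds a locally maximum $k$-cut in an expected number of steps that is polynomial in $n$ and linear in $\phi$.
\end{corollary}

\subsection{Network coordination games}

In a network coordination game, each edge carries a $k\times k$ payoff matrix shared by its two endpoints. Each player chooses one of $k$ strategies and receives the sum of the payoffs on its edges. In the smoothed model of \cite{bkm}, all matrix entries are independent, with values in $[-1,1]$ and densities at most $\phi$. This is the pairwise model with a separate weight for each entry.

\begin{corollary}
On every graph, best-response dynamics with a schedule independent of the payoffs reaches a pure Nash equilibrium within an expected $\phi\,n^{Ck^4}$ rounds.
\end{corollary}

\section{Discussion}\label{sec:diss}

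\subsection{Rules that depend on the weights}

It remains open whether the factor $\log\log n$ in Theorem \ref{thm:any} can be removed. It enters only through Lemma \ref{lm:tree}. The proof of Theorem \ref{thm:main} does not apply to an adversary, because it uses the fact that most moves of a slow run are forced by earlier moves. The exponent in Theorem \ref{thm:main} is large, and we have not tried to reduce it.

\subsection{Statistical accuracy and normalized scores}

Our theorems bound the time to reach a stable labeling and say nothing about its quality. Guarantees of accuracy, such as those in \cite{lz}, need assumptions on the signal. The network algorithm in \cite{lz} also divides the scores by the community sizes, whereas we subtract a penalty. Normalized scores do not come from a pairwise objective, and our results do not cover them.

\section{Proofs}\label{sec:proof}

This section proves Theorem \ref{thm:main}. We condition on the schedule, so it is deterministic. Fix $0<\epsilon<1/(\phi n^2)$.

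The plan is as follows. A long run with total gain at most $\epsilon$ contains a window that forces $r$ linearly independent functions of $w$ to be small, where $r$ is at least proportional to the number of nodes that move. We reconstruct this window from $O(k^4r)$ hints, however many moves it contains. There are $n^{O(k^4r)}$ choices of hints, and each succeeds with probability at most $(2\phi\epsilon)^r$.

\subsection{Preliminaries}\label{sec:prelim}

A \emph{form} is an integer vector $(u,\beta)\in\Z^p\times\Z$. Its \emph{value} is $\iprod{u}{w}+\lambda\beta$, and its \emph{random part} is $u$. Each entry $J_{ij}(g,h)$ is specified as a form. Hence so is each score, each gain, and each integer combination of these. The form of a score of node $i$ has entries at most $n$ in absolute value, and its random part is supported on the weights touching $i$.

A move of type $(j,g,h)$ leaves the scores of $j$ unchanged. For $i\ne j$, it adds $J_{ij}(h',h)-J_{ij}(h',g)$ to $B_{ih'}$. This gives the following observation.
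\begin{quote}
$(\star)$ The form of the change in a score between two times is determined by the types of the moves made in between.
\end{quote}
We use two combinations of gains that consist only of such changes. We call them \emph{relations}.
\begin{itemize}
\item A \emph{repeat} is the difference between the gains of two moves of the same type $(i,g,h)$. It equals the change in $B_{ih}$ minus the change in $B_{ig}$.
\item A \emph{loop} consists of successive moves $g_0\to g_1\to\dots\to g_m=g_0$ of one node $i$; other nodes may move in between. If these moves are made from the labelings $z^1,\dots,z^m$, the form of the loop is that of their total gain,
\begin{equation}\label{eq:loop}
\sum_{a=1}^{m-1}\big[B_{ig_a}(z^a)-B_{ig_a}(z^{a+1})\big]+\big[B_{ig_0}(z^m)-B_{ig_0}(z^1)\big].
\end{equation}
\end{itemize}
By $(\star)$, the form of a relation is determined by the types of the moves from its first move to its last. Its random part is supported on the weights touching $i$.

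Consider a sequence of improving moves with total gain at most $\epsilon$. Every relation in it has value in $[-\epsilon,\epsilon]$, and every loop has value in $(0,\epsilon]$. By (\ref{eq:lambda}), no integer multiple of $\lambda$ lies in $(0,\epsilon]$. Therefore
\begin{equation}\label{eq:nonzero}
\text{every loop in such a sequence has a nonzero random part.}
\end{equation}

We need three lemmas, which are proved in Appendix \ref{sec:tech}. The first extends the usual anti-concentration bound to forms that are chosen adaptively.

\begin{lemma}\label{lm:adaptive}
Consider a deterministic procedure that accesses $w$ only by querying the values of forms. Each query may depend measurably on the earlier answers, and its random part must be linearly independent of the earlier random parts. For every $r\ge1$, the probability that the procedure makes at least $r$ queries and the first $r$ answers lie in $[-\epsilon,\epsilon]$ is at most $(2\phi\epsilon)^r$.
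\end{lemma}

For a subspace $U\subseteq\R^p$, let $U_i$ be the set of vectors in $U$ that are supported on the weights touching $i$.

\begin{lemma}\label{lm:dim}
If each weight touches at most four nodes, then $\sum_{i}\dim U_i\le4\dim U$.
\end{lemma}

The third lemma handles the nodes that never move. Their labels affect each comparison of two scores through an unknown real threshold. The lemma says that few hints are needed to make all these comparisons exactly.

\begin{lemma}\label{lm:sign}
Let $T\ge1$ be an integer and $Q=8nT$. There is a deterministic online procedure, called a predictor, that reads at most $T$ real numbers $y_1,y_2,\dots$ and outputs a sign after each one. An input may be accompanied by a hint from $\{-1,0,1\}\times[Q]$. The predictor has the following property.

Suppose that all differences $y_a-y_b$ are values of forms that lie in one $d$-dimensional subspace of $\R^{p+1}$ and have entries at most $4n$ in absolute value. Then for every $\theta\in\R$ there is a choice of at most $4d+1$ hints for which the $a$-th output is $\sign(y_a-\theta)$ for every $a$.
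\end{lemma}

\subsection{A window with many relations}

Let $b$ be the least integer with $(8/5)^b>kn$. Put $R=2^b$ and $T=nR$. Since $(8/5)^{3/2}>2$, we have $R\le2(kn)^{3/2}\le2n^3$ and $T\le2n^4$. Divide time into \emph{epochs} of $R$ rounds. A \emph{window} is a set of rounds obtained from an epoch by halving it zero or more times. An epoch has fewer than $2R$ windows.

Call an epoch \emph{slow} if there is a labeling from which the algorithm, run during that epoch, moves in every round and has total gain at most $\epsilon$. This is an event depending on $w$. Fix a slow epoch and such a run.

For a window $W$, we record relations as follows. After each move in $W$, say of type $(i,g,h)$:
\begin{itemize}
\item if this type has occurred earlier in $W$, record the repeat formed by this move and the first occurrence in $W$;
\item if $i$ has left $h$ earlier in $W$, record the loop from its latest departure from $h$ to this move.
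\end{itemize}
Let $U(W)$ be the span of the random parts of the recorded relations, and let $r(W)=\dim U(W)$. Let $s(W)$ be the number of pairs $(i,g)$ such that node $i$ leaves label $g$ during $W$. Then $1\le s(W)\le kn$.

\begin{lemma}\label{lm:window}
Some window satisfies $s(W)\le16k\,r(W)$.
\end{lemma}

\begin{proof}
Suppose not, and let $W$ have halves $W_1$ and $W_2$. If a pair $(i,g)$ is counted in both halves, then $i$ returns to $g$ between its two departures. A loop of $i$ is then recorded in $W$, and $U(W)_i\neq\{0\}$ by (\ref{eq:nonzero}). By Lemma \ref{lm:dim}, there are at most $4r(W)$ such nodes. Thus
\[
s(W_1)+s(W_2)-s(W)\le4k\,r(W)<\tfrac14s(W),
\]
and so $s(W)\ge\frac45\big(s(W_1)+s(W_2)\big)$. By induction, a window of $2^a$ rounds has $s(W)\ge(8/5)^a$. For the whole epoch this exceeds $kn$, a contradiction.
\end{proof}

\subsection{Reconstructing the window}

We now define a decoder. It knows the specification of the model, the schedule and the position of the window $W$. It is not told $w$ or the labeling at the start of $W$. It may query values of forms as in Lemma \ref{lm:adaptive}, and it receives a set of hints of two kinds.
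\begin{itemize}
\item A \emph{move hint} names a step and a type.
\item A \emph{sign hint} names a step, a quadruple $(i,g,h,h')\in[n]\times[k]^3$, and an element of $\{-1,0,1\}\times[Q]$.
\end{itemize}
The decoder keeps one predictor from Lemma \ref{lm:sign} for each quadruple. The number of possible hints is at most
\begin{equation}\label{eq:alphabet}
T\,nk^3(3Q+1)\le98n^{13}<n^{18}.
\end{equation}

\paragraph{The state of the decoder.} Before step $t$, the decoder holds the types of the earlier moves in $W$. It also holds the span $U^t$ of the random parts of the relations recorded so far, and the values $\iprod uw$ for all $u\in U^t$. Initially there are no moves and $U^t=\{0\}$.

Let $z^t$ be the labeling before step $t$. Suppose that node $i$ has already moved in $W$, so that the decoder knows its label $g=z_i^t$. If type $(i,g,h)$ has occurred in $W$, let $\gamma_{igh}$ be the gain of its first occurrence. Put $\gamma_{igg}=0$. For these labels $h$, define
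\[
Y^t_{ih}=B_{ih}(z^t)-B_{ig}(z^t)-\gamma_{igh}.
\]
By $(\star)$, the decoder can compute the form of $Y^t_{ih}$. Call $h$ \emph{visible} at $i$ if $Y^t_{ih}$ is defined and its random part lies in $U^t$. In that case the decoder can also compute its value. The current label $g$ is always visible. For two visible labels,
\begin{equation}\label{eq:compare}
B_{ih}(z^t)-B_{ih'}(z^t)=\big(Y^t_{ih}-Y^t_{ih'}\big)-\theta_{ighh'},
\qquad \theta_{ighh'}=\gamma_{igh'}-\gamma_{igh}.
\end{equation}
The threshold $\theta_{ighh'}$ is unknown to the decoder, but it does not depend on $t$.

\paragraph{One step of the decoder.} At step $t$, the decoder does the following.
\begin{itemize}
\item[1.] For each node $i$ that has already moved, with current label $g$, and each pair of visible labels $h<h'$, it feeds the value of $Y^t_{ih}-Y^t_{ih'}$ to predictor $(i,g,h,h')$, together with the sign hint for this step if there is one. It takes the output as the sign of (\ref{eq:compare}).
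\item[2.] If there is a move hint for this step, it makes that move. Otherwise it finds the first node in $\pi_t$ that has already moved and has a visible label scoring strictly higher than its current label. It moves this node to the smallest of its best visible labels. If there is no such node, it makes no move.
\item[3.] It computes the forms of the relations recorded after this move and considers them in turn. Whenever a random part is outside the current span, it queries the value of that form and enlarges the span.
\end{itemize}
If the hints or the signs are inconsistent, the decoder halts. For a fixed window and a fixed set of hints, this is a procedure of the kind described in Lemma \ref{lm:adaptive}.

\begin{lemma}\label{lm:decode}
Let $W$ be the window from Lemma \ref{lm:window}, and let $r=r(W)$. There is a set of at most $100k^4r$ hints with which the decoder makes exactly $r$ queries, all with answers in $[-\epsilon,\epsilon]$.
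\end{lemma}

\begin{proof}
Write $s=s(W)$ and $U=U(W)$. We define the hints from the true run, with $U^t$, $Y^t_{ih}$ and visibility computed along that run.

Give a move hint for each move of a type that has not yet occurred in $W$. There are at most $ks$ of these. Also give a move hint for each move of an earlier type whose target label is not visible. Such a move records a repeat with random part outside $U^t$, so there are at most $r$ of them. Every remaining move is made by a node that has already moved, and goes to a visible label.

Next consider the inputs to predictor $(i,g,h,h')$ along the true run. There are at most $T$ of them. By (\ref{eq:compare}), the difference of the inputs at steps $t$ and $t'$ is
\[
B_{ih}(z^t)-B_{ih'}(z^t)-B_{ih}(z^{t'})+B_{ih'}(z^{t'}).
\]
Its form has entries at most $4n$ in absolute value, and its random part is supported on the weights touching $i$. That random part lies in $U$, because $h$ and $h'$ are visible at both steps. All these forms therefore lie in $U_i\times\R$. By Lemma \ref{lm:sign} with $\theta=\theta_{ighh'}$, at most $4\dim U_i+5$ sign hints make every output of this predictor correct.

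At most $s$ nodes move in $W$, and $s\le16kr$. By Lemma \ref{lm:dim}, the total number of hints is at most
\[
ks+r+k^3(16r+5s)\le(16k^2+1+16k^3+80k^4)\,r\le100k^4r .
\]

We check by induction on $t$ that the decoder reproduces the true moves. Suppose that it has done so before step $t$. Then all its signs at step $t$ are correct, so any node that it regards as having a better visible label is unstable. If there is a move hint, the decoder makes the true move. If the true run makes no move, then $\pi_t$ contains no unstable node, and the decoder makes no move either.

In the remaining case, the true move takes a node $i$ to a visible label $h$. The decoder sees that $h$ beats the current label of $i$. No earlier node in $\pi_t$ is unstable, so it selects $i$. The label $h$ is the smallest maximizer among all labels, hence also among the visible ones. The decoder again makes the true move.

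The queries are therefore relations of the true run whose random parts form a basis of $U$. There are $r$ of them, and their values lie in $[-\epsilon,\epsilon]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Fix an epoch. If it is slow, then by Lemmas \ref{lm:window} and \ref{lm:decode} there are a window, an integer $r\ge1$ and a set of at most $100k^4r$ hints for which the decoder receives $r$ answers in $[-\epsilon,\epsilon]$. There are fewer than $4n^3$ windows, and by (\ref{eq:alphabet}) there are at most $n^{1800k^4r}$ such sets of hints. Lemma \ref{lm:adaptive} and a union bound give
\[
\Prob\{\text{the epoch is slow}\}\le4n^3\sum_{r\ge1}\left(2\phi\epsilon\,n^{1800k^4}\right)^r .
\]
Hence
\begin{equation}\label{eq:slow}
\Prob\{\text{the epoch is slow}\}\le K\phi\epsilon,\qquad K=16\,n^{1800k^4+3}.
\end{equation}
Indeed, either the ratio of the geometric series is at most $1/2$, or the right side of (\ref{eq:slow}) exceeds one.

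Take $\epsilon=\delta/(2K\phi)$, which is less than $1/(\phi n^2)$, and let $m=2\lceil2n^2/\epsilon\rceil$. By (\ref{eq:slow}) and Markov's inequality, with probability at least $1-\delta$ fewer than half of the first $m$ epochs are slow. On this event, suppose that the run from some initializer moves in every round of these epochs. It gains more than $\epsilon$ in each epoch that is not slow, and so more than $2n^2$ in total. This contradicts $|F|\le n^2$. Therefore $N\le mR\le\phi\,n^{Ck^4}/\delta$.

Finally, no labeling is visited twice, so $N\le k^n$. Integrating the tail bound up to $k^n$ gives $\E N\le\phi\,n^{Ck^4}(1+n\log k)$. Enlarging $C$ completes the proof. \qed

\appendix

\section{Proof for arbitrary updates}\label{sec:any}

\subsection{Preliminaries}

Let $T=2^M$ with $n^{10}\le T<2n^{10}$, and put $\kappa=\log_2(4M)$. Then $\kappa=O(\log\log n)$ and $T\ge120nk\kappa$. We keep the notions of Section \ref{sec:prelim} and the assumption $0<\epsilon<1/(\phi n^2)$.

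A \emph{partition tree} is obtained by splitting $[T]$ into two intervals and splitting these in turn until single points remain. The intervals that arise, including $[T]$, are its \emph{segments}. The \emph{hull} of an interval is the smallest segment that contains it.

\begin{lemma}\label{lm:tree}
There is a collection of at most $16M$ partition trees with the following property. Take any $L$ intervals in $[T]$, each with at least two points and with a color in $[n]$, such that intervals of the same color are disjoint. Then for some tree in the collection, one can select at least $L/(30\kappa)-n$ of the intervals so that selected intervals of the same color have disjoint hulls.
\end{lemma}

The proof is in Appendix \ref{sec:tech}.

\subsection{A key lemma}

Fix a partition tree, a set $S\subseteq[n]$ and a number $\rho\ge1$. A \emph{word} on a segment $W$ assigns a type of move to each time in $W$. It need not come from an actual run. A \emph{loop of color $i$} in a word is an interval whose first and last letters are moves of $i$, and in which the moves of $i$ form a closed walk on the labels. By $(\star)$ and (\ref{eq:loop}), the letters in this interval define its form.

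Call a loop of color $i$ \emph{usable} if
\begin{itemize}
\item[(a)] $i\in S$, and the form has a nonzero coefficient on a weight touching $i$ and a node outside $S$;
\item[(b)] the value of the form lies in $[-\epsilon,\epsilon]$.
\end{itemize}
Only (b) depends on $w$. A \emph{marked word} is a word together with a set of usable loops, called marks, such that marks of the same color have disjoint hulls. Define the random variable
\[
Z(W)=\sum_{\text{marked words on }W}\rho^{\,\text{number of marks}} .
\]

\begin{lemma}\label{lm:count}
$\Prob\{Z([T])>(2nk^2)^T\}\le4n\rho T^3\phi\epsilon$.
\end{lemma}

\begin{proof}
Put $x=2\rho T^2\phi\epsilon$. We may assume $nx\le1$, since otherwise the bound is trivial. Let the segment $W$ split into $W_1$ and $W_2$. In a marked word on $W$, the marks with hull $W$ have distinct colors, which form a set $V\subseteq S$. Let $Z_V(W)$ be the part of $Z(W)$ with this set equal to $V$. Then $Z_\emptyset(W)=Z(W_1)Z(W_2)$.

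Fix $V\ne\emptyset$. Every other mark lies in $W_1$ or $W_2$, and its color is outside $V$, because its hull meets $W$. For $a=1,2$, let $Z^V(W_a)$ be the part of $Z(W_a)$ coming from marked words with no mark of a color in $V$. Then $1\le Z^V(W_a)\le Z(W_a)$.

Let $E_V$ be the set of weights that touch a node of $V$ and a node outside $S$. Condition on all the other weights. Each weight touches at most two nodes, so no weight in $E_V$ touches a node of $S\setminus V$. The conditioning therefore determines the sets of marked words counted by $Z^V(W_1)$ and $Z^V(W_2)$.

Given one marked word from each set, there are at most $T^{2|V|}$ ways to choose a loop satisfying (a) for each color in $V$. Within $E_V$, the forms of these loops involve disjoint sets of weights, and each has a nonzero integer coefficient. So they all satisfy (b) with conditional probability at most $(2\phi\epsilon)^{|V|}$. It follows that
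\[
\E\,\frac{Z_V(W)}{Z(W_1)Z(W_2)}\le\E\,\frac{Z_V(W)}{Z^V(W_1)Z^V(W_2)}\le x^{|V|}.
\]
Summing over nonempty $V$ and applying Markov's inequality gives
\[
\Prob\{Z(W)>2Z(W_1)Z(W_2)\}\le(1+x)^n-1\le2nx .
\]

There are $T-1$ splits. Outside an event of probability at most $2nxT$, each of them satisfies $Z(W)\le2Z(W_1)Z(W_2)$. A single point contains no loop, so it has $Z\le nk^2$. Multiplying through the tree gives $Z([T])\le(2nk^2)^T$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:any}}

Let $\mathcal E$ be the event that some sequence of $T$ improving moves has total gain at most $\epsilon$. Fix $w\in\mathcal E$ and such a sequence.

Divide the moves of each node into successive groups of $k$, discarding a remainder. Each group passes through $k+1$ labels, counted with repetition, and so contains a loop. This gives at least $T/k-n$ loops, and those of the same color occupy disjoint intervals. By Lemma \ref{lm:tree}, there are a tree in the collection and at least
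\[
\frac{T}{30k\kappa}-2n\ge\frac{T}{60k\kappa}
\]
loops whose hulls are disjoint within each color. They all satisfy (b).

Choose $S\subseteq[n]$ uniformly at random. By (\ref{eq:nonzero}), each of these loops satisfies (a) with probability at least $1/4$. The fraction that do so lies in $[0,1]$ and has mean at least $1/4$. It is therefore at least $1/8$ with probability at least $1/7$. In that case there is a marked word with at least $T/(480k\kappa)$ marks. With $\rho=(4nk^2)^{480k\kappa}$, this implies $Z([T])\ge(4nk^2)^T$.

Now average over $w$, and apply Lemma \ref{lm:count} for each fixed $S$ and each of the at most $16M$ trees. We obtain
\[
\Prob\{\mathcal E\}\le7\cdot16M\cdot4n\rho T^3\phi\epsilon=K'\phi\epsilon,
\qquad K'\le n^{Ck\log\log n}.
\]
Take $\epsilon=\delta/(K'\phi)$, which is less than $1/(\phi n^2)$. Outside $\mathcal E$, every $T$ successive improving moves gain more than $\epsilon$, so $N^*\le T(2n^2/\epsilon+1)$. This proves the tail bound. The bound on the expectation follows from $N^*\le k^n$ as before. \qed

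\section{Proofs of Technical Lemmas}\label{sec:tech}

\begin{proof}[Proof of Lemma \ref{lm:adaptive}]
Let $\omega$ be a fixed list of $r$ forms with linearly independent random parts, and let $X_\omega\in\R^r$ be the vector of their values. The matrix of random parts has a nonsingular $r\times r$ submatrix. Its determinant is an integer, so it is at least one in absolute value. Conditioning on the other $p-r$ weights and changing variables shows that $X_\omega$ has a density bounded by $\phi^r$.

Let $D_\omega$ be the set of $x\in[-\epsilon,\epsilon]^r$ such that, when the procedure is given the answers $x_1,\dots,x_r$, its first $r$ queries are $\omega$. The procedure is deterministic, so these countably many measurable sets are disjoint. The event in the lemma implies $X_\omega\in D_\omega$ for some $\omega$. Its probability is therefore at most
\[
\sum_\omega\phi^r\,\mathrm{vol}(D_\omega)\le(2\phi\epsilon)^r .\qedhere
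\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:dim}]
Call $e\in[p]$ a leading index of a subspace if it is the position of the first nonzero entry of some vector in that subspace. By Gaussian elimination, the number of leading indices equals the dimension. Every leading index of $U_i$ is a leading index of $U$, and its weight touches $i$. Each leading index of $U$ thus arises for at most four nodes.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:sign}]
The predictor works in phases. During a phase it holds a closed interval $I$ containing $\theta$, starting with $I=\R$. For an input outside $I$, the sign is determined by the side on which the input lies. The first input $y\in I$ of the phase comes with a hint giving its sign. The predictor outputs the same sign for later inputs in $I$ until it receives another hint.

We place this second hint at the first input $y'\in I$ whose true sign is different. Then $y'\ne y$, and $\theta$ lies in the closed interval between $y$ and $y'$. Divide that interval into $Q$ equal closed pieces. The hint gives the sign for $y'$ and the index of a piece containing $\theta$. This piece becomes the new $I$, and the phase is complete.

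All outputs are then correct. If $m$ phases are completed, at most $2m+1$ hints are used. It remains to show that $m\le2d$, and we may assume $1\le m\le T$.

Let $\Delta_a=y'-y$ in phase $a$. Then $0<|\Delta_{a+1}|\le|\Delta_a|/Q$, so
\[
(Q-1)\sum_{a'>a}|\Delta_{a'}|<|\Delta_a| .
\]
Hence the $Q^m$ sums $\sum_ac_a\Delta_a$ with $c_a\in\{0,\dots,Q-1\}$ are distinct. By assumption, $\Delta_a$ is the value of a form $f_a$ in the given subspace. The $Q^m$ integer vectors $\sum_ac_af_a$ are then distinct, and their entries are at most $4nT(Q-1)$ in absolute value.

The vectors of a $d$-dimensional subspace are determined by a suitable set of $d$ coordinates. Therefore
\[
Q^m\le\big(8nT(Q-1)+1\big)^d\le Q^{2d},
\]
which gives $m\le2d$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:tree}]
For $c\in[T-1]$, the \emph{cut} $c$ separates $c$ from $c+1$. Its \emph{order} is the exponent of $2$ in $c$. An interval \emph{spans} the cut if it contains both points. A \emph{block of level $\ell$} is an interval $(a2^\ell,(a+1)2^\ell]$ of $[T]$ with $a$ an integer. An interval lies in a block of level $\ell$ exactly when it spans no cut of order at least $\ell$. A block of level $\ell+1$ spans exactly one cut of order at least $\ell$. In particular, an interval with at least two points spans a unique cut of largest order.

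\emph{The trees.} Let $q<4M$ be a power of two, and let $0\le a<q$. Choose the levels $0$ and $M$, and all levels between them that are congruent to $a$ modulo $q$. For consecutive chosen levels $\ell<\ell'$, split each block of level $\ell'$ into its first block of level $\ell$ and the remainder. Split the remainder in the same way until one block of level $\ell$ is left.

This defines a tree $\mathcal T(q,a)$. Every suffix of a block of level $\ell'$ that is a union of blocks of level $\ell$ is a segment. In $\mathcal T(1,0)$, every block of every level is a segment. Our collection consists of these trees and their mirror images, and has at most $16M$ members.

\emph{Grouping the intervals.} List the intervals of one color from left to right as $I_1,I_2,\dots$. Let $c_j$ be the cut of largest order spanned by $I_j$, and let $o_j$ be that order. Call $j\ge2$ an \emph{ascent} if $o_{j-1}\le o_j$. Over all colors there are at least $L-n$ consecutive pairs of intervals. Reflection of $[T]$ preserves the orders of cuts, so we may assume that there are at least $(L-n)/2$ ascents.

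Assign to an ascent $j$ the power of two $q$ for which
\[
q/4<o_j-o_{j-1}+1\le q/2 .
\]
Then $2\le q<4M$, so at most $\kappa$ values occur. Fix the most frequent value $q$. Within each color, divide the ascents with this value into successive groups of five, discarding a remainder. The number of groups is at least $(L-n)/(10\kappa)-n$.

To a group $j_1<\dots<j_5$ we attach the range $(c_{j_1-1},c_{j_5}]$. Groups of the same color have disjoint ranges. Say that a tree \emph{serves} the group if some segment inside its range contains an interval of its color. There are two cases.

\emph{Case 1: $o_{j-1}\ge o_j$ for some $j$ with $j_1\le j<j_5$.} Take the largest such $j$. Then $o_j\le o_{j+1}$, either by maximality or because $j+1=j_5$ is an ascent. The block of level $o_j+1$ containing $I_j$ spans only one cut of order at least $o_j$, namely $c_j$. It therefore lies in $(c_{j-1},c_{j+1}]$. So $\mathcal T(1,0)$ serves the group.

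\emph{Case 2: $o_{j-1}<o_j$ whenever $j_1\le j<j_5$.} Then $q\ge4$. Each of $j_2,\dots,j_5$ raises the order by at least $q/4$, so $o_{j_5}\ge o_{j_1}+q$. The interval $(o_{j_1-1},o_{j_1}]$ has fewer than $q/2$ integers and contains neither $0$ nor $M$. For at least half of the values of $a$, it therefore contains no chosen level. For such an $a$ there are consecutive chosen levels with
\[
\ell\le o_{j_1-1},\qquad o_{j_1}<\ell'\le\ell+q\le o_{j_5}.
\]
The interval $I_{j_1}$ lies in a block $D$ of level $\ell'$. This block does not span $c_{j_5}$, so $D\subseteq[1,c_{j_5}]$. Since $c_{j_1-1}$ has order at least $\ell$, the set $D\cap(c_{j_1-1},T]$ is a segment of $\mathcal T(q,a)$. It contains $I_{j_1}$ and lies in the range of the group. So $\mathcal T(q,a)$ serves the group.

If at least a third of the groups are in Case 1, use $\mathcal T(1,0)$. Otherwise, by averaging over $a$, some $\mathcal T(q,a)$ serves at least a third of all groups. For each served group, select one interval of its color inside the serving segment. Selected intervals of the same color have their hulls in disjoint ranges. Their total number is at least
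\[
\frac13\left(\frac{L-n}{10\kappa}-n\right)\ge\frac{L}{30\kappa}-n .\qedhere
\]
\end{proof}

\end{document}
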